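\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\EE}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\pE}{p_{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\ee}{\mathrm e}
\newcommand{\lev}{\operatorname{lev}}

\begin{document}

\title{The sharp constant in the ``second'' Kahn--Kalai Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ``second'' Kahn--Kalai Conjecture, recently proved by OpenAI, says that the threshold $p_c(H)$ for $G_{n,p}$ to contain a graph $H$ is $O(\pE(H)\log v_H)$, where $\pE(H)$ is the lower bound given by expected subgraph counts. We find the optimal constant: uniformly in $n$ and $H$,
\[
p_c(H)\le(1+o(1))\,\pE(H)\ln v_H\qquad\text{as } v_H\to\infty,
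\]
and certain spanning star forests give equality.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Throughout, $H$ is a graph with $v_H\le n$ vertices and $e_H\ge1$ edges. Let $N(G,I)$ be the number of (unlabeled) copies of $I$ in $G$, so that $G_{n,p}$ has on average $\EE_pX_I:=N(K_n,I)p^{e_I}$ copies of $I$. The \emph{threshold} $p_c(H)$ is the $p$ at which $G_{n,p}$ contains a copy of $H$ with probability $1/2$. The \emph{graphic} and \emph{fractional expectation thresholds} are
\begin{align*}
\pE(H)&=\min\{p:\EE_pX_I\ge 1/2\ \ \forall I\sub H\},\\
\pE^*(H)&=\min\{p:\EE_pX_I\ge N(H,I)/2\ \ \forall I\sub H\},
\end{align*}
and Markov's inequality gives $\pE(H)\le\pE^*(H)\le p_c(H)$.

Kahn and Kalai \cite{KK} conjectured that $p_c(H)=O(\pE(H)\log v_H)$. This is known, following \cite{MNSZ}, as their ``second'' conjecture, and it is not a consequence of the first, which was proved by Park and Pham \cite{PP}. The corresponding bound with $\pE^*$ is due to Frankston, Kahn, Narayanan and Park \cite{FKNP}. Dubroff, Kahn and Park \cite{DKP} showed that $\pE^*(H)=O(\pE(H)\log^2n)$, and hence that
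\[
p_c(H)=O(\pE(H)\log v_H\log^2n).
\]
Tran \cite{Tran} lowered the $\log^2 n$ to $\log(2e_H)$, and the conjecture itself was then proved by OpenAI \cite{OAI1}. Our main result is that its implied constant is asymptotically $1$.

\begin{thm}\label{MT}
For each $\eps>0$ there is a $v_0$ such that if $n\ge v_H\ge v_0$ and
\[
p=\min\{1,(1+\eps)\pE(H)\ln v_H\},
\]
then $G_{n,p}$ contains a copy of $H$ with probability at least $1-\eps$. In particular,
\[
p_c(H)\le(1+o(1))\,\pE(H)\ln v_H\qquad\text{as } v_H\to\infty.
\]
\end{thm}

No smaller constant is possible:

\begin{prop}\label{sharp}
If $H$ is a spanning forest of $K_n$ made up of $\lceil\ln^2n\rceil$ stars whose sizes differ by at most one, then $p_c(H)\ge(1-o(1))\pE(H)\ln n$.
\end{prop}

For sparse graphs we prove a bound that matches the threshold for the disappearance of isolated vertices.

\begin{thm}\label{MTsparse}
For fixed $C$, if $\pE(H)\le C/n$, then $p_c(H)\le(1+o(1))\ln n/n$.
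\end{thm}

The bounds of \cite{DKP,Tran} come from comparing $\pE^*$ with $\pE$. That route cannot reach Theorem~\ref{MT}, whatever constant one has in \cite{FKNP}, because the comparison really does lose: a matching with $m=\lfloor\sqrt n\rfloor$ edges has $\pE\sim 2m/(\ee n^2)$ and $\pE^*\sim2m/n^2$. We do use such a comparison, but only in error terms, where its constant is harmless. The form we need is \cite[Conjecture 1.6]{DKP}, and we include a short proof.

\begin{lem}\label{spread}
There is an absolute constant $K_0$ such that $N(H,F)\le N(K_n,F)(K_0\pE(H))^{e_F}$ for every $F$ without isolated vertices.
\end{lem}

Section~\ref{sec.prelim} reduces Theorems~\ref{MT} and \ref{MTsparse} to a differential inequality, Lemma~\ref{key}. Section~\ref{sec.large} proves this inequality outside the sparsest range, using a structural lemma whose proof is given in Section~\ref{sec.shape}. The sparsest range is treated in Section~\ref{sec.small}, and Lemma~\ref{spread} in Section~\ref{sec.spread}.

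\subsection*{Usage}
Graphs on $[n]$ are identified with their edge sets, and $V(J)$ is the set of vertices covered by $J$. The set of $J$-neighbors of vertices of $S$ is $N_J(S)$, and $N_J[S]=N_J(S)\cup S$. The maximum degree of $H$ is $\Delta$. Asymptotic notation refers to a sequence of pairs $(n,H)$ with $v_H\to\infty$, and we pass to subsequences freely.

\section{Proof preview and preliminaries}\label{sec.prelim}

For Theorem~\ref{MT} let $q=\pE(H)$. For Theorem~\ref{MTsparse} let $q=C/n$, and add isolated vertices to make $v_H=n$. In either case
\begin{equation}\label{sparse}
\EE_qX_I\ge1/2\qquad\forall I\sub H.
\end{equation}
Set $b=nq$ and $\ell=\ln v_H$. We may assume $q\le1/\ell$. Two easy ranges of Theorem~\ref{MT} are disposed of at the end of Section~\ref{sec.small}:

\begin{prop}\label{forests}
If $b\to0$, or if $v_H>n^{1/3}$ and $b\to\beta\in(0,1)$, then $G_{n,q\ell}$ contains a copy of $H$ with probability $1-o(1)$.
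\end{prop}

What remains is covered by four cases. Fix a small $\eps>0$, and attach to each case a number $\kappa$:
\[
\begin{array}{lll}
\text{Case 1:}& v_H>n^{1/3},\ \ b=\Theta(1), & \kappa=(1+\eps)/n;\\
\text{Case 2:}& v_H>n^{1/3},\ \ b\to\infty,\ \ b=o(\ln n),\quad & \kappa=\eps q;\\
\text{Case 3:}& v_H>n^{1/3},\ \ b=\Omega(\ln n), & \kappa=(1+\eps)q;\\
\text{Case 4:}& v_H\le n^{1/3},\ \ b=\Omega(1), & \kappa=\eps q.
\end{array}
\]

\subsection*{Admissible copies and prices}
In Cases 1--3 every copy of $H$ in $K_n$ is \emph{admissible}. In Case 4 fix an equipartition $[n]=V_1\cup V_2$, and call a copy admissible if its vertices of degree at least $b\sqrt\ell$ lie in $V_1$ and its other non-isolated vertices lie in $V_2$. Let $B$ be a uniformly random admissible copy, viewed as the image of $H$ under a random injection. With $K=9K_0\ge1$,
\begin{equation}\label{Bspread}
\pr(J\sub B)\le(Kq)^{|J|}\qquad\forall J\sub K_n.
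\end{equation}
This follows from Lemma~\ref{spread}. Indeed, the probability equals $N(H,J)/N(K_n,J)$ in Cases 1--3. In Case 4 it is at most $(3/n)^{|V(J)|}$ times the number of embeddings of $J$ in $H$, and so at most $3^{|V(J)|}N(H,J)/N(K_n,J)$.

Fix a sufficiently small $\delta>0$ and then a sufficiently large $M$. Implied constants may depend on $\eps,\delta,M$. For $s\ge0$ take, independently of each other and of $B$,
\begin{itemize}
\item $W\sim G_{n,r}$, where $r=1-\ee^{-s}$;
\item $Y\sim G_{n,\delta q}$;
\item for each $f\in K_n$, a number $w_f\in[2,2\ee^M]$ with probability density $1/(Mw)$.
\end{itemize}
The \emph{price} of $f$ is $0$ if $f\in W$, is $1$ if $f\in Y\sm W$, is $w_f$ if $f\in B\sm(W\cup Y)$, and is infinite otherwise. Let $A$ be an admissible copy of least total price (ties being broken by a fixed rule), let $\phi$ be its price, and put
\[
T=A\sm(W\cup Y)\sub B,\qquad V=V(T),\qquad k=\lceil\phi+\ell^2\rceil .
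\]
Thus $\phi=|(A\cap Y)\sm W|+w(T)\le2\ee^Me_H$, and $|V|\le2|T|\le k$.

Let $g_f\ge0$ be the amount by which $\phi$ drops if $f$ is added to $W$, and set
\[
g=\sum_fg_f,\qquad \Phi=\Phi(s)=\EE\phi,\qquad\Gamma=\Gamma(s)=\EE g .
\]
As $s$ grows, each absent pair enters $W$ at rate $1$, so $\Phi'=-\Gamma$. Finally let
\[
s_0=\eps q\ell,\qquad s_1=s_0+\kappa\ln e_H .
\]

\begin{lem}\label{key}
In each of Cases 1--4, if $v_H$ is large then $\Phi\le\kappa\Gamma+\ell^2$ for all $s\in[s_0,s_1]$.
\end{lem}

\subsection*{Sketch}
The set $T$ is a priced version of the ``fragments'' of \cite{ALWZ,FKNP,PP}. We first show that it is nearly a star forest. The usual count of fragments hides $T$ in a random graph. We hide part of it in the sparse graph $Y$ and the rest in the much denser $W$, which gains a factor of order $\ell$ on each edge that is easy to recover from the others.

Next we move a leaf of $T$ to a random position in $B$. This preserves the law of $B$ and destroys only one edge $e$ of $T$. If the new copy often fails to supply a substitute for $e$, then $e$ has a large $g_e$ for that copy \emph{whatever the value of $w_e$}. Since $w_e$ ranges over many scales, such edges contribute little to $\Phi$. Otherwise $e$ has many substitutes. In the critical situation their endpoints dominate almost all of $B$, and \eqref{sparse} then shows that there are at least about $1/q$ of them. This is the source of the constant $1$.

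\subsection*{Small points}
By \eqref{sparse}, every $I\sub H$ has $n^{v_I}q^{e_I}\ge1/2$, so
\begin{equation}\label{dens}
e_I\le d\,v_I,\qquad\text{where } d:=2\ln n/\ln(1/q)=o(\ln n).
\end{equation}
Note that $d\le4$ if $b\le\sqrt n$. Applying \eqref{sparse} to a largest star gives $n(\ee b/\Delta)^\Delta\ge1/2$, whence
\begin{equation}\label{deg}
\Delta=O(b+\ln n),\qquad\text{and}\qquad \Delta=o(\ln n)\ \text{ if } b=o(\ln n).
\end{equation}

We need the following version of the minimal fragment argument of \cite{PP}. A \emph{$j$-fragment} for a graph $R$ is a set of at most $j$ pairs whose union with $R$ contains an admissible copy.

\begin{lem}\label{halve}
Let $j\ge1$ and $p\ge Kq$, and let $B$, $R$ and $R'\sim G_{n,p}$ be independent. The probability that $B$ contains a $j$-fragment for $R$ but no $(j/2)$-fragment for $R\cup R'$ is at most $(4Kq/p)^{j/2}$.
\end{lem}

\begin{proof}
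Fix $R$. On the event in question take a minimal $J\sub B$ such that $Z=R'\cup J$ contains a $j$-fragment for $R$. Then $|J|>j/2$, $J\cap R'=\emptyset$, and by minimality $J$ lies in every $j$-fragment for $R$ contained in $Z$. So each $Z$ arises from at most $2^j$ pairs $(R',J)$. Since $\pr(R'=Z\sm J)\le p^{-|J|}\pr(R'=Z)$, a union bound using \eqref{Bspread} gives $2^j(Kq/p)^{j/2}$.
\end{proof}

An event holds \emph{typically} if its probability is $1-\ee^{-\omega(\ell)}$, uniformly for $s\in[s_0,s_1]$. There is a fixed $c>0$ such that
\begin{equation}\label{ksmall}
\text{typically } k\le n^{1-c}.
\end{equation}
In Case 4 this is trivial. In Cases 1--3, $W$ contains a union of $\Omega(\ln n)$ independent copies of $G_{n,16Kq}$. We use at most $\frac13\log_2n$ of them in Lemma~\ref{halve}, starting from $j=n\ln n\ge e_H$.

Call a quantity \emph{negligible} if its expectation is $o(\Phi+\ell^2)$. As $e_H\le\ee^{2\ell}$, any nonnegative quantity that is always $O(e_H)$ and typically $o(k)$ is negligible.

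If $f\in(A\cap Y)\sm W$ then $g_f\ge1$. Moreover, adding $f$ to $Y$ cannot increase $g_f$. Hence
\begin{equation}\label{Ycost}
\EE|(A\cap Y)\sm W|\le\sum_f\EE[\mathbf 1_{f\in Y}\,g_f]\le\delta q\Gamma,
\end{equation}
and it remains for Lemma~\ref{key} to bound $\EE w(T)$.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $h=\lceil\ln^2n\rceil$. Fix the $h$ centers, and distribute the other vertices among them uniformly, subject to the prescribed star sizes. A given set of $j<\sqrt n$ pairs lies in the resulting copy with probability at most $(\lceil n/h\rceil/(n-h-\sqrt n))^j$. For $j\ge\sqrt n$ the probability is at most $n^hh^{-j}$, because an unconditioned uniform assignment has the prescribed (most likely) sizes with probability at least $n^{-h}$. Both bounds are $((1+o(1))/h)^j$. The random copy always contains a copy of each $I\sub H$, so $\pE(H)\le(1+o(1))/h$.

The obstruction to containing $H$ is domination, as in \cite{Kriv}. For fixed $\eta\in(0,1)$ and $p=(1-\eta)\ln n/h$, the probability that $G_{n,p}$ has a dominating set of size $h$ is at most
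\[
n^h\big(1-(1-p)^h\big)^{n-h}\le\exp\big(h\ln n-n^{\eta-o(1)}\big)\to0.\qedhere
\]
\end{proof}

\subsection*{Reduction}
We now derive Theorems~\ref{MT} and \ref{MTsparse} from Lemma~\ref{key} and Proposition~\ref{forests}. The lemma says that $(\Phi(s)-\ell^2)\ee^{s/\kappa}$ is nonincreasing on $[s_0,s_1]$, so $\Phi(s_1)\le\ell^2+2\ee^M$. Thus at $s=s_1$, with probability $1-o(1)$, $B$ contains an $\ell^3$-fragment for $W\cup Y$. Now apply Lemma~\ref{halve} $O(\ln\ell)$ times, with $p=q\sqrt\ell$, until the fragment is empty. The total failure probability is $O(\ell^{-1/4}\ln\ell)$. We conclude that $G_{n,p}$ contains a copy of $H$ with probability $1-o(1)$ for some
\[
p\le\kappa\ln e_H+(\eps+o(1))q\ell .
\]
Here $\ln e_H\le2\ell$ always, and $\ln e_H\le(1+o(1))\ell$ in Cases 1--3 by \eqref{dens}. Since $\eps$ is arbitrary, Case 1 gives Theorem~\ref{MTsparse}. Theorem~\ref{MT} also follows, since Proposition~\ref{forests} lets us assume in Case 1 that $1/n\le(1+o(1))q$.\qed

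\section{Proof of Lemma~\ref{key} for ``large'' $q$ or small $H$}\label{sec.large}

A \emph{branch vertex} is a vertex of $T$-degree at least $2$. An edge of $T$ is \emph{crowded} if it is within $B$-distance $2$ of another edge of $T$. It is \emph{good} if it can be written as $xu$, where
\begin{itemize}
\item $\deg_T(x)=1$ and $\deg_B(u)\le21Kb$, and
\item each $v\in N_B(x)$ has at most $2b\ell^{-1/4}$ $B$-neighbors in $V$.
\end{itemize}
The following is proved in Section~\ref{sec.shape}.

\begin{lem}\label{shape}
Typically:
\begin{enumerate}
\item[(a)] in Case 1, only $o(k)$ edges of $B$ meet crowded edges;
\item[(b)] in Case 2, $|T|=o(k)$;
\item[(c)] in Cases 3 and 4, there are $o(k)$ branch vertices, and all but $o(k)$ edges of $T$ are good.
\end{enumerate}
\end{lem}

Case 2 of Lemma~\ref{key} is immediate from (b) and \eqref{Ycost}. In the other cases we vary $B$ while holding $W,Y,w$ fixed, and we write $T(B)$, $\phi(B)$, $g_f(B)$ when needed. For $e\in T(B)$ define the graph of \emph{substitutes}
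\[
U_e=\{f:\ g_f(B)\ge(1-\delta)w_e\},
\]
and abbreviate $N_{U_e}(S)$ to $U_e(S)$.

A \emph{scheme} is a finite list of triples $(B,e,B')$, called \emph{switches}, in which $B,B'$ are admissible and $e\in B\sm B'$. Each switch has a nonnegative weight, and neither the list nor the weights depend on $W,Y,w$. The \emph{load} of the scheme is the largest total weight of the switches with a given $(e,B')$. A switch is \emph{effective} if $e\in T(B)$, $T(B)-e\sub B'$, and $T(B')\sm B$ is either empty or a single pair outside $U_e$.

\begin{lem}\label{switch}
For a scheme of load $L$, the sum of $(\text{weight})\cdot w_e$ over the effective switches starting at the random copy $B$ has expectation at most $L\Gamma/(\delta M)$.
\end{lem}

\begin{proof}
Consider an effective switch. If $T(B')\sub B$ then $\phi(B')\ge\phi(B)$, and if $T(B')\sm B=\{f\}$ then $\phi(B')\ge\phi(B)-g_f(B)$. Either way $\phi(B')\ge\phi(B)-(1-\delta)w_e$. Since $T(B)-e\sub B'$, adding $e$ to $W$ brings $\phi(B')$ down to at most $\phi(B)-w_e$. Hence $g_e(B')\ge\delta w_e$.

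Now $g_e(B')$ does not depend on $w_e$, as $e\notin B'$, and $\EE[w_e\mathbf 1_{w_e\le t}]\le t/M$ for all $t\ge0$. So for each fixed switch,
\[
\EE[w_e\mathbf 1_{\text{effective}}]\le\EE g_e(B')/(\delta M).
\]
Multiply by the weights, sum, and divide by the number of admissible copies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key} in Cases 3 and 4]
The scheme has one switch, of weight $1/n$, for each admissible $B$ and $(x,u,y)$ with
\[
e=xu\in B,\qquad\deg_B(u)\le21Kb,\qquad y\notin N_B[u],
\]
the copy $B'$ being the image of $B$ under the transposition $(x\,y)$. In Case 4 we also require $y$ to be isolated in $B$ and in the same $V_i$ as $x$. Given $B'$ and $(x,u)$, we must have $y\in N_{B'}(u)$, and $\deg_{B'}(u)=\deg_B(u)$. So the load is at most $42Kq$.

In Case 3 call a vertex \emph{heavy} in a copy if its degree is at least $\delta b$, and \emph{light} otherwise. By \eqref{dens} there are $o(n)$ heavy vertices. Call a switch \emph{bad} if $e$ is the unique edge of $T(B)$ at $x$, and either
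\begin{itemize}
\item two edges of $T(B')$ meet $\{x,y\}$, or
\item we are in Case 3, $x\in V(T(B'))$, and $y$ is heavy in $B'$.
\end{itemize}
A bad switch is determined by $(B',x,y)$. The first alternative requires that $x$ or $y$ be a branch vertex of $T(B')$, or that both lie in $V(T(B'))$. So by Lemma~\ref{shape}(c) and \eqref{ksmall}, the total weight of bad switches \emph{ending} at a uniformly random copy is typically $o(k)$. It is always at most $2e_H$, so it is negligible. The total weight of bad switches starting at $B$ has the same expectation, so is negligible as well.

The edges of $T$ that are not good contribute negligibly to $w(T)$. Write each good edge as $e=xu$, as in the definition; distinct edges then have distinct $x$'s. We split these edges into three classes.

\medskip\noindent
(i) \emph{Edges with $|U_e(N_B(x))|\ge\delta n$.} For such an edge,
\[
\delta n(1-\delta)w_e\le\sum_{v\in N_B(x)}\sum_{f\ni v}g_f .
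\]
When we sum over $e$, each $v$ occurs at most $2b\ell^{-1/4}$ times. So this class has total price $o(q)g$.

\medskip\noindent
(ii) \emph{In Case 3 only, the other edges with $x$ light and $|N_B(U_e(x))|\ge(1-2\delta)n$.} We first note that
\begin{equation}\label{dom}
\text{if } |S|=o(n) \text{ and } |N_B(S)|\ge(1-4\delta)n, \text{ then } q|S|\ge1-\eps/4 .
\end{equation}
To see this, join each vertex of $N_B(S)\sm S$ to one of its $B$-neighbors in $S$. This gives a star forest $I\sub B$ with $m\ge(1-5\delta)n$ edges, and by \eqref{sparse},
\[
\frac12\le\EE_qX_I\le\binom n{|S|}\binom nm(q|S|)^m .
\]
Taking $m$th roots gives \eqref{dom}, as $\delta$ is small.

Let $\chi(v)$ be $1$ for heavy $v$ and $1/2$ for light $v$. We claim that
\[
\sum_{v\in U_e(x)}\chi(v)\ge(1-\eps/4)/q .
\]
This is clear if $|U_e(x)|\ge2/q$. Otherwise the light vertices of $U_e(x)$ have at most $2\delta n$ neighbors in all, and \eqref{dom} applies to the heavy ones. Thus
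\[
(1-\delta)(1-\eps/4)\,w_e\le q\sum_{v\neq x}\chi(v)g_{xv}.
\]
The $x$'s are distinct and light, so on summing over $e$ each $g_f$ receives total coefficient at most $q$. So this class has total price at most $(1+\eps/2)qg$.

\medskip\noindent
(iii) \emph{All remaining good edges.} Assume $k\le n^{1-c}$, as we may by \eqref{ksmall}. Consider the switches $(x,u,y)$ with
\[
y\notin V\cup U_e(N_B(x)),
\]
and also $y\notin N_B(U_e(x))$ if we are in Case 3 and $x$ is light. There are at least $\delta n/2$ of them, and we claim that each is effective or bad.

Suppose one is not bad. We have $T-e\sub B'$. Every pair in $B'\sm B$ is of the form $yv$ with $v\in N_B(x)$, or $xv$ with $v\in N_B(y)$, and $T(B')$ contains at most one of these pairs. Pairs of the first form are not in $U_e$. Pairs of the second form do not exist in Case 4. In Case 3 they are not in $U_e$ if $x$ is light. If $x$ is heavy they are not in $T(B')$, since $y$ is then heavy in $B'$. So the switch is effective.

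By Lemma~\ref{switch}, the expected total price of this class is at most $84Kq\Gamma/(\delta^2M)+o(\Phi+\ell^2)$.

\medskip
Adding the three bounds and \eqref{Ycost}, we find in Case 3 that
\[
\Phi\le\Big(1+\frac\eps2+\delta+\frac{84K}{\delta^2M}+o(1)\Big)q\Gamma+o(\Phi+\ell^2),
\]
and in Case 4 the same bound without the term $1+\eps/2$. The lemma follows.
\end{proof}

\section{Proof of Lemma~\ref{shape}}\label{sec.shape}

Everything here rests on one counting statement.

\begin{lem}\label{encode}
Fix an integer $j$. For disjoint $J,J'\sub K_n$ and $W'\sub K_n$, let $\mathcal E(J,J',W')$ be a set of admissible copies containing $J\cup J'$. The probability that $\phi\le j$ and that $B\in\mathcal E(J,J',W\cup J')$ for some partition $T=J\cup J'$ is at most
\[
2^j\max\sum_{J'\sub A'\sm J}\pr\big(B\in\mathcal E(J,J',W')\big)\,(\delta q)^{-|J|}r^{-|J'|},
\]
the maximum being over $W'$, admissible $A'$, and $J$ with $|J|\le j/2$.
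\end{lem}

\begin{proof}
Fix $w$. Call $(W,Y,J,J')$ \emph{possible} if, for some value of $B$, we have $\phi\le j$ and $J,J'$ partition $T$. It is enough to bound the sum of $\pr(W)\pr(Y)\pr(B\in\mathcal E(J,J',W\cup J'))$ over possible quadruples.

For such a quadruple put $W'=W\cup J'$ and $Y'=Y\cup J$. Let $A'$ be an admissible copy in $W'\cup Y'$ with $|A'\sm W'|$ minimum, chosen as a function of $(W',Y')$. Comparing $A'$ with the optimal copy $A$ for a value of $B$ as above, we get
\[
|A'\sm W'|=|(A'\cap Y)\sm W|+|A'\cap J|\le|(A\cap Y)\sm W|+|J|\le j .
\]
So the original price of $A'$ exceeds that of $A$ by at most
\[
|J\sm A'|-w(T\sm A')\le-|T\sm A'| .
\]
Optimality of $A$ forces $T\sub A'$. Thus, given $(W',Y')$, the set $J$ is one of the at most $2^j$ subsets of $A'\sm W'$, and $J'\sub A'\sm J$. These choices determine $(W,Y)$, and
\[
\pr(W)\pr(Y)\le\pr(W')\pr(Y')\,r^{-|J'|}(\delta q)^{-|J|}.
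\]
Summing over $(W',Y')$ gives the lemma.
\end{proof}

We use three consequences, whose hypotheses are understood to hold uniformly in $k$ and $J$. Call a set of pairs \emph{thin} if it contains $o(k\ell)$ edges of each admissible copy.

\begin{enumerate}
\item[(R1)] Let $\mathcal E(J)$ be events for $B$ with $\pr(J\sub B,\ \mathcal E(J))\le q^{|J|}\ee^{-\omega(k)}$ whenever $|J|\le k/2$. Then typically $\mathcal E(T)$ fails.
\item[(R2)] Assign to each $(J,W')$ a family of $\ee^{O(k)}$ thin sets. Then typically $|J'|=o(k)$ for every partition $T=J\cup J'$ in which $J'$ lies in a set assigned to $(J,W\cup J')$.
\item[(R3)] Assign to each $J$ a family of $\ee^{O(k)}$ sets, each of $o(k/q)$ pairs. Then typically each set assigned to $T$ contains $o(k)$ edges of $B\sm T$.
\end{enumerate}

To prove these, apply Lemma~\ref{encode} with $j$ equal to each possible value of $k$ in $[\ell^2,n^{1-c}]$, and sum the resulting bounds $\ee^{-\omega(k)}$. For (R1) allow only $J'=\emptyset$. For (R2), recall \eqref{Bspread} and note that $r\ge\eps q\ell/2$. For any fixed $\eta>0$, the partitions with $|J'|\ge\eta k$ then contribute at most
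\[
\ee^{O(k)}\sum_{i\ge\eta k}\binom{o(k\ell)}{i}\Big(\frac{2K}{\eps\ell}\Big)^i=\ee^{-\omega(k)} .
\]
Finally (R3) follows from (R1), since $\binom{o(k/q)}{i}(Kq)^i=\ee^{-\omega(k)}$ for $i=\lceil\eta k\rceil$.

For the rest of this section, assertions about $T$ are meant to hold typically.

\subsection*{Stars}
Let $\Sigma$ be a star with $i$ edges, vertex-disjoint from a graph $J_0$, with $o(n)$ vertices in all. Conditioning on the preimages of the vertices of $J_0$ shows that
\begin{equation}\label{star}
\pr(\Sigma\sub B\mid J_0\sub B)\le(3/n)^{i+1}\sum_v\deg_H(v)^i .
\end{equation}

In Cases 1 and 2 let $J$ be a maximal matching of $T$. By \eqref{deg} the pairs meeting $V(J)$ form a thin set, so $|T\sm J|=o(k)$ by (R2). Hence
\begin{equation}\label{match}
\text{in Cases 1 and 2, all but $o(k)$ edges of $T$ are components of $T$.}
\end{equation}
In Case 2, the right side of \eqref{star} with $i=1$ is $O(1/n)=o(q)$. By \eqref{Bspread} and (R1), only $o(k)$ components of $T$ are single edges. This proves (b).

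Now consider Cases 3 and 4. We claim that $d|V|=o(k\ell)$. In Case 3 this follows from \eqref{dens}. In Case 4, if $d|V(J)|>8k$ then
\[
\pr(J\sub B)\le(3v_H/n)^{|V(J)|}\le n^{-|V(J)|/2}\le q^{2k},
\]
so (R1) gives $d|V|\le8k$. Let $J\sub T$ be minimal with $V(J)=V$; it is a star forest. The pairs inside $V(J)$ form a thin set by \eqref{dens}, so $J'=T\sm J$ has $o(k)$ edges by (R2).

In Case 3 the right side of \eqref{star} is at most $O(d/b)\,(O(q))^i$, and $d/b\to0$. In Case 4, where $\Delta=O(b\ln n)$, it is at most $n^{-1/2}q^i$ for $i\le\sqrt{\ln n}$, while trivially only $o(k)$ components of $T$ have more edges than this. So in both cases (R1) gives
\begin{equation}\label{fewstars}
\text{only $o(k)$ components of $T$ are stars (single edges included).}
\end{equation}
A branch vertex either lies in $V(J')$, or is the center of a star of $J$ that meets $V(J')$, or is the center of a star component of $T$. So there are $o(k)$ branch vertices. If an edge of $J$ joins two branch vertices, then its end of $J$-degree $1$ lies in $V(J')$. So
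\begin{equation}\label{pendant}
\text{all but $o(k)$ edges of $T$ have an end of $T$-degree $1$.}
\end{equation}

\subsection*{Common neighbors}
Let $a=\max\{2,b\ell^{-1/4}\}$. In every case,
\begin{equation}\label{outside}
\text{$B$ has $o(k)$ edges from $V$ to }\{v\notin V:|N_B(v)\cap V|\ge a\}.
\end{equation}
Indeed, fix $\eta>0$ and a set $V$ of at most $k$ vertices. Let $F$ range over the graphs between $V$ and its complement that have at least $\eta k$ edges, and in which each degree outside $V$ is $0$ or at least $a$. Then
\[
\sum_F(Kq)^{|F|}\le\ell^{-\eta k}\exp\Big(n\sum_{i\ge a}\Big(\frac{\ee\ell Kqk}{i}\Big)^i\Big)\le\ell^{-\eta k}\exp\big(O(\ell^{5/2}k^2/n)\big)=\ee^{-\omega(k)},
\]
and \eqref{outside} follows from \eqref{Bspread} and (R1).

\begin{proof}[Proof of (a)]
Here $a=2$ and $1/q=\Theta(n)$. By (R3), $B\sm T$ has $o(k)$ edges inside $V$. A crowded edge that is a component of $T$ meets either one of these edges or an edge counted in \eqref{outside}. With \eqref{match}, this shows that there are $o(k)$ crowded edges. Now apply (R3) to the sets of all pairs meeting $Z$, for $Z\sub V$ of size $o(k)$. It shows that $o(k)$ edges of $B\sm T$ meet crowded edges. An edge of $T$ that meets a crowded edge is itself crowded.
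\end{proof}

\begin{proof}[Proof of (c)]
It remains to count the edges that are not good.

For $t\ge20Kb$ let $Z(t)$ be the set of vertices of $V$ with degree at least $t$ in $B\sm T$. If $m$ specified vertices lie in $Z(t)$, then $B\sm T$ contains at least $tm/2$ of the at most $mn$ pairs meeting them. In \eqref{Bspread} this costs a factor at most $(2\ee Kb/t)^{tm/2}$. Summing over subsets of $V$ and using (R1), we get
\begin{equation}\label{Z}
b\sqrt\ell\,|Z(b\sqrt\ell/2)|=o(k)\qquad\text{and}\qquad b\,|Z(20Kb)|\le k\ell^{1/8}.
\end{equation}

Let $S_1=\{v:\deg_T(v)\ge a\}$. Then $|S_1|\le k/a$, and $|S_1|=o(k)$ since $S_1$ consists of branch vertices. We claim that
\begin{equation}\label{S1}
\text{$o(k)$ edges of $T$ meet $S_1$.}
\end{equation}
For $S\sub S_1$, let $J$ consist of the edges of $T$ that miss $S$, together with one edge at each vertex of $S$, and let $J'=T\sm J$. As $S\sub V(J)$, there are at most $2^k$ possibilities for $S$ given $J$. By (R2), to show that $o(k)$ edges of $T$ meet $S$ it is therefore enough to find a thin set that contains $J'$ and is determined by $S$ and $W\cup J'$.

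First take $S=S_1$ in Case 3, and $S=S_1\cap V_2$ in Case 4. An admissible copy has at most $b\sqrt\ell\,|S|\le k\ell^{3/4}$ edges meeting $S$, so the pairs meeting $S$ form a thin set. This proves \eqref{S1} in Case 3.

In Case 4 take next $S=\{v\in S_1:\deg_T(v)\ge b\sqrt\ell/2\}$, so that $|S|\le2k/(b\sqrt\ell)$. Since $nr=O(b\ell)$, a Chernoff bound shows that typically each of the at most $\ee^\ell$ vertices of $V(B)$ has $W$-degree at most $b\ell^{5/4}$. Then $W\cup J'$ has $O(k\ell^{3/4})$ edges meeting $S$, and these edges form a thin set. The vertices of $S_1$ not yet treated lie in $V_1$ and have $T$-degree less than $b\sqrt\ell/2$. They therefore belong to $Z(b\sqrt\ell/2)$, and \eqref{Z} completes the proof of \eqref{S1}.

If $a=2$, then \eqref{fewstars} and \eqref{S1} give $|T|=o(k)$, and we are done. So let $a=b\ell^{-1/4}$. By \eqref{Z}, at most $a|Z(20Kb)|=o(k)$ edges of $T$ meet $Z(20Kb)\sm S_1$. Thus all but $o(k)$ edges of $T$ have both ends of $B$-degree at most $21Kb$.

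Finally let $S_2=\{v\in V:|N_B(v)\cap V|>2a\}$. By \eqref{dens}, $|S_2|\le dk/a$, so the number of pairs between $S_2$ and $V$ is at most $dk^2/a=o(k/q)$. By (R3), $o(k)$ of these pairs are in $B\sm T$. Each vertex of $S_2\sm S_1$ lies in more such edges than edges of $T$. With \eqref{S1}, it follows that $B$ has $o(k)$ edges between $S_2$ and $V$. Together with \eqref{outside}, this shows that only $o(k)$ vertices of $V$ have a $B$-neighbor $v$ with $|N_B(v)\cap V|>2a$. In view of \eqref{pendant}, all but $o(k)$ edges of $T$ are good.
\end{proof}

\section{Proofs for ``small'' $q$}\label{sec.small}

In Case 1 we need about $n$ substitutes for an edge, where before we needed $1/q$. To get them we move both ends of the edge, and also randomize their new neighbors.

\begin{proof}[Proof of Lemma~\ref{key} in Case 1]
Here $e_H\le4n$ and $\Delta=o(\ln n)$. Let $D=\lceil16/\delta\rceil$, so that at most $\delta n/2$ vertices have degree greater than $D$.

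For a copy $B$ and $e=xu\in B$ with $x<u$, choose vertices $y_1,y_2$ of $B$-degree at most $D$, and a vertex $z_v$ for each $v\in N_B(\{y_1,y_2\})$. We require these $m\le2D+2$ \emph{chosen} vertices to be at $B$-distance at least $5$ from each other and from $e$. Each such choice gives a switch of weight $n^{-m}$, with $B'=\pi(B)$ for the involution
\[
\pi=(x\,y_1)(u\,y_2)\prod_v(v\,z_v).
\]

In $B'$, the pair $y_1y_2$ is an edge, and the neighbors of $x$ and $u$ are exactly the $z_v$'s. So a switch ending at $B'$ is determined by $x$, $u$, an ordered edge $y_1y_2$ of $B'$, and the $\pi$-images of the $m-2$ vertices of $N_{B'}(\{x,u\})$. Hence the load is at most $2e_H/n^2\le8/n$.

Call a switch \emph{bad} if two edges of $T(B')$ meet the set of vertices moved by $\pi$. Let $t_1,\dots,t_{2D+2}$ be independent uniform vertices. By the description just given, the total weight of the bad switches ending at $B'$ is at most
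\[
\sum_{(y_1,y_2):\,y_1y_2\in B'}\pr_t\Big(\text{two edges of $T(B')$ meet }\{y_1,y_2\}\cup\bigcup_iN_{B'}[t_i]\Big).
\]
This is always at most $2e_H$. For uniformly random $B'$, Lemma~\ref{shape}(a) shows that typically only $o(k)$ edges of $B'$, and only $o(k)$ sets $N_{B'}[t]$, meet two edges of $T(B')$. The configurations in which two different sets from $\{y_1,y_2\},N_{B'}[t_1],N_{B'}[t_2],\dots$ meet $T(B')$ contribute $O(\Delta^2k^2/n)$, which is typically $o(k)$. As in Section~\ref{sec.large}, the total weight of the bad switches starting at $B$ is therefore negligible.

We may ignore crowded edges, and assume $k\le n^{1-c}$. If $g\ge n\,w(T)$, call every uncrowded edge \emph{tied}. Otherwise call an uncrowded edge $e$ tied if
\[
|U_e(N_B[e])|\ge(1-\delta)n .
\]
In the latter situation a tied $e$ has at least $(1-2\delta)n$ substitutes joining $N_B[e]$ to the complement of $N_B[V]$. The sets $N_B[e]$ of uncrowded edges are disjoint, so no pair is counted for two edges. In either situation, then,
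\begin{equation}\label{tied}
\sum_{e\text{ tied}}w_e\le\frac{g}{(1-\delta)(1-2\delta)n}.
\end{equation}

Let $e=xu$ be uncrowded and not tied, and note that $|U_e|\le g\le nk$. Pick $y_1,y_2$ and then the $z_v$'s uniformly and independently. With probability at least $\gamma:=(\delta/2)^{2D+2}$, the $y_i$ have degree at most $D$ and no chosen vertex lies in $U_e(N_B[e])$. At a cost of $O(\Delta^4k/n)=o(1)$ in probability, we may also require that
\begin{itemize}
\item the chosen vertices are at $B$-distance at least $5$ from each other and from $V$, and
\item no pair of $U_e$ joins the balls of radius $2$ (in $B$) about two different chosen vertices.
\end{itemize}
We obtain switches of total weight at least $\gamma/2$, all with $T-e\sub B'$.

For these switches, consider the pairs of $B'\sm B$. The images of the edges at $y_1,y_2$, and of the edges other than $e$ at $x,u$, join $N_B[e]$ to a chosen vertex. The other pairs of $B'\sm B$ are $y_1y_2$ and images of edges at a $v$ or a $z_v$; each of these joins the balls of radius $2$ about two different chosen vertices. So $B'\sm B$ misses $U_e$, and each of our switches is effective or bad.

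Combining Lemma~\ref{switch}, \eqref{tied} and \eqref{Ycost} gives
\[
\Phi\le\Big(\frac{16}{\gamma\delta M}+\frac1{(1-\delta)(1-2\delta)}+\delta b\Big)\frac\Gamma n+o(\Phi+\ell^2),
\]
which is enough, since $b=O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{forests}]
Since $b<1$, a cycle of length $j$ has expected count at most $b^j/(2j)<1/2$, and a tree with $j$ edges has expected count at most $nb^j$. So by \eqref{sparse}, $H$ is a forest whose components have at most $\ln(2n)/\ln(1/b)$ edges.

Suppose $b\to0$. Let $\lambda=\min\{\ell,1/b\}\to\infty$ and $p=\lambda q\le1/n$. Suppose $H$ has $m\ge1$ components isomorphic to a tree $\tau$ with $j\ge1$ edges. As in \cite[Claim 5.1]{DKP}, \eqref{sparse} gives $(\EE_qX_\tau)^m/m!\ge1/2$, so $\EE_qX_\tau\ge m/(2\ee)$. The number $Z$ of components of $G_{n,p}$ isomorphic to $\tau$ satisfies
\[
\EE Z\ge\lambda^j(1-p)^{(j+1)n}\,\EE_qX_\tau\ge\frac{(\lambda/9)^jm}{2\ee},\qquad
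\EE Z(Z-1)\le\frac{(\EE Z)^2}{(1-p)^{(j+1)^2}} .
\]
By Chebyshev's inequality, $\pr(Z<m)=O((9/\lambda)^j+j^2/n)$. There are at most $4^j$ trees with $j$ edges, and $j=o(\ln n)$, so these probabilities sum to $o(1)$.

Now suppose $v_H>n^{1/3}$ and $b\to\beta\in(0,1)$. Let $H$ have $v$ non-isolated vertices, and let $I\sub H$ be a star forest covering them, so that $e_I\ge v/2$. The exponential generating function of stars is coefficientwise at most $z(\ee^z-1)$. Choosing $z>0$ with $z\ee^z=1$, we get
\[
\frac12\le\EE_qX_I\le b^{v/2}\,\frac{n!}{(n-v)!\,n^v}\,z^{-v}\exp\big(nz(\ee^z-1)\big)\le b^{v/2}\,\frac{n!\,\ee^n}{(n-v)!\,n^v}.
\]
This is false if $v=(1-o(1))n$, so $v\le(1-2\eta)n$ for some fixed $\eta>0$.

Embed the nontrivial components in $G_{n,q\ell}$ one at a time, each by breadth-first search from an unused vertex. When a vertex is processed, expose its edges to the currently unused vertices and select its children among its neighbors. If there are too few neighbors, discard all vertices of the present attempt and restart the component. No pair is exposed twice. We have $nq\ell=\Theta(\ln n)$ and $\Delta=o(\ln n)$, so while $\eta n$ vertices remain unused, each of the at most $n$ steps fails with probability $n^{-\Omega(1)}$. A failure discards $O(\ln n)$ vertices. So with probability $1-o(1)$ only $o(n)$ vertices are discarded, and the embedding is completed.
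\end{proof}

\section{Proof of Lemma~\ref{spread}}\label{sec.spread}

Sampling at geometrically growing densities, and ordering edges by their share of the copies of $F$, are ideas from the proof of Talagrand's conjecture in \cite{OAI2}, which builds on work of Pham; see the exposition \cite{FP}. The orthogonal expansion is used in the spirit of Li \cite{Li}.

Regard $H$ as an edge set in $K_n$, and let $\theta=2\pE(H)$, so that $N(K_n,S)\ge\theta^{-|S|}$ for all $S\sub H$. Let $F$ have $m\ge1$ edges, with $N(H,F)>0$. For $e\in H$ let $\lambda_e$ be the fraction of the copies of $F$ in $H$ that contain $e$; thus $\lambda_e\le1$ and $\sum\lambda_e=m$. List the edges of $H$ by decreasing $\lambda_e$, and cut the list into blocks $D_0,D_1,\dots$ with $|D_j|=2^j$ (the last may be shorter).

Let $(\xi_f)_{f\in K_n}$ be independent and uniform on $[0,1]$. Put
\[
r_i=\min\{1,64\cdot16^i\theta\},\qquad\lev(f)=\min\{i\ge0:\xi_f\le r_i\}.
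\]
Let $h$ be the indicator of the event that no permutation $\sigma$ of $[n]$ satisfies
\begin{equation}\label{levels}
\sum_{e\in D_j}\lev(\sigma e)\le2^{j+1}\qquad\forall j.
\end{equation}
We claim that $\EE h\le1/4$.

Write $\psi=\sum_{S\sub K_n}\psi_S$ for the orthogonal (Hoeffding) decomposition of a function of $\xi$: the term $\psi_S$ depends only on the variables in $S$, and has mean zero in each of them. The norm
\[
\|\psi\|_*=\sum_S\theta^{|S|/2}\|\psi_S\|_2
\]
is multiplicative for functions of disjoint sets of variables. Since $h$ is invariant under permutations of $[n]$, Parseval's identity gives $\|h_S\|_2^2\le\theta^{|S|}\EE h$ for $S\sub H$. So for any $\psi$ depending only on $(\xi_e)_{e\in H}$,
\begin{equation}\label{dual}
|\EE h\psi|\le(\EE h)^{1/2}\|\psi\|_* .
\end{equation}

On $[0,1]$ define $u_i=r_i^{-1}\mathbf 1_{[0,r_i]}$, $a_0=u_0$, and $a_i=u_i-u_{i-1}$ for $i\ge1$. Then $\sum a_i=1$ (a finite sum), and $a_i$ is supported on $[0,r_i]$. For $i\ge1$, $a_i$ has mean zero and $\|a_i\|_2^2=1/r_{i-1}-1/r_i$. Hence $\|a_0\|_*\le9/8$ and $\|a_i\|_*\le4^{1-i}/8$ for $i\ge1$, so that $\sum_i2^i\|a_i\|_*\le2$. Let
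\[
\psi_j=\sum\prod_{e\in D_j}a_{i_e}(\xi_e),\qquad\psi=\prod_j\psi_j,
\]
where the sum is over $(i_e)_{e\in D_j}$ with $\sum i_e\le2^{j+1}$. The omitted terms sum to $1-\psi_j$, so
\[
\|1-\psi_j\|_*\le2^{-2^{j+1}-1}\Big(\sum_i2^i\|a_i\|_*\Big)^{|D_j|}\le2^{-2^j-1},
\]
and
\[
\|1-\psi\|_*\le\prod_{j\ge0}\big(1+2^{-2^j-1}\big)-1<\frac12 .
\]
Wherever $\psi\ne0$, the identity permutation satisfies \eqref{levels}. So $h\psi=0$, and \eqref{dual} gives
\[
\EE h=\EE h(1-\psi)\le(\EE h)^{1/2}/2,
\]
which proves the claim.

Now let
\[
Q=\sum_{F'}\prod_{f\in F'}32^{-\lev(f)},
\]
where $F'$ runs over the copies of $F$ in $K_n$. Since $\EE\,32^{-\lev(f)}\le\sum_i32^{-i}r_i\le128\theta$, we have $\EE Q\le N(K_n,F)(128\theta)^m$. If $\sigma$ satisfies \eqref{levels}, then
\[
\sum_{e\in H}\lambda_e\lev(\sigma e)\le\sum_j2^{j+1}\max_{e\in D_j}\lambda_e\le2+4\sum_{j\ge1}\sum_{e\in D_{j-1}}\lambda_e\le6m .
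\]
The AM--GM inequality, applied to the copies of $F$ in $\sigma H$, then gives $Q\ge N(H,F)32^{-6m}$. Such a $\sigma$ exists with probability at least $3/4$, so
\[
N(H,F)\le\tfrac43N(K_n,F)(2^{37}\theta)^m,
\]
and the lemma holds with $K_0=2^{39}$.\qed

\end{document}
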